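\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bw}{\mathbf{w}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\spr}{spr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propos}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Nonuniqueness of evolutionary solutions in ideal MHD]{A nonuniqueness criterion for Riemann problems, and an application to ideal magnetohydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

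\begin{abstract}
We show that the evolutionary (Lax) conditions and the entropy condition do not select a unique solution of the equations of ideal magnetohydrodynamics in one space dimension. For every polytropic gas there is an open set of Riemann data which admit, on any bounded time interval, a continuum of solutions. Each of them has exactly seven discontinuities, all evolutionary, and is Lipschitz continuous in between. The proof rests on a criterion, valid for general systems of conservation laws, which turns a linear instability of a self-similar solution into nonuniqueness.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Riemann problems with large data}

The uniqueness theory for a strictly hyperbolic system of conservation laws
\begin{equation}\label{e:sys}
\p_tU+\p_xF(U)=0,\qquad U\in\R^n,
\end{equation}
is by now satisfactory when the total variation is small: Bressan and De Lellis \cite{BDL} proved that in this class it is enough to require that the shocks be admissible (see also the survey \cite{Bre}). Much less is known for large data, even for the Riemann problem
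\begin{equation}\label{e:rp}
U(0,x)=U_-\ \text{ for }x<0,\qquad U(0,x)=U_+\ \text{ for }x>0.
\end{equation}
Uniqueness of the self-similar solution among $BV$ solutions was obtained by DiPerna \cite{DiP} for genuinely nonlinear systems of two equations, and by Chen, Frid and Li \cite{CFL} for gas dynamics. For general systems, the results of Li and Yu \cite{LY}, Schochet \cite{Sch} and Lewicka \cite{Lew1,Lew2} assume that the small waves bouncing between the large discontinuities are not amplified.

On the negative side, Sever \cite{Sev} constructed a system of five equations for which a Riemann problem has more than one self-similar entropy solution. More recently, convex integration has produced nonunique solutions in one space dimension: see Chen, Vasseur and Yu \cite{CVY}, and, for Riemann data for the $p$-system, Krupa \cite{Kru1,Kru2} and the preprint \cite{CI}. Those solutions are highly oscillatory.

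Here we consider piecewise Lipschitz solutions with finitely many admissible discontinuities. Our general result, Theorem~\ref{t:crit}, is a condition on a finite matrix which implies that \eqref{e:sys}--\eqref{e:rp} has a continuum of such solutions. The principle that an unstable self-similar solution yields nonuniqueness was formulated by Jia and \v{S}ver\'ak \cite{JS} for the Navier--Stokes equations (see also \cite{ABC}). For patterns of shocks, the corresponding linear eigenvalue problem was studied by Lin and Schecter \cite{LS}.

\subsection{Magnetohydrodynamics}

Our main result concerns the $7\times7$ system of ideal magnetohydrodynamics (MHD) for a polytropic gas:
\begin{equation}\label{e:mhd}
\begin{cases}
\p_t\rho+\p_X(\rho u)=0,\\
\p_t(\rho u)+\p_X(\rho u^2+P)=0,\\
\p_t(\rho\bv)+\p_X(\rho u\bv-B\bb)=0,\\
\p_t\bb+\p_X(u\bb-B\bv)=0,\\
\p_t(\rho E)+\p_X\big((\rho E+P)u-B\,\bb\cdot\bv\big)=0.
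\end{cases}
\end{equation}
The velocity is $(u,\bv)\in\R\times\R^2$, the magnetic field is $(B,\bb)\in\R\times\R^2$ with $B\neq0$ constant, and
$$
P=p+\frac{|\bb|^2}2,\qquad
\rho E=\frac p{\gamma-1}+\rho\,\frac{u^2+|\bv|^2}2+\frac{|\bb|^2}2,\qquad\gamma>1.
$$
The second law of thermodynamics does not give uniqueness for \eqref{e:mhd}, because it allows the so-called intermediate shocks. The classical remedy is to admit only \emph{evolutionary} discontinuities: fast and slow shocks, rotational discontinuities and contact discontinuities (see Jeffrey and Taniuti \cite{JT}, and Falle and Komissarov \cite{FK}). Solutions obeying this restriction are called \emph{regular}.

The restriction appears to restore uniqueness for the Riemann problem, and it has been examined in detail by Torrilhon \cite{Tor} and by Takahashi and Yamada \cite{TY1,TY2}. These works deal with self-similar solutions only. As noted in \cite{TY1}, no general uniqueness proof was available even in that class. Moreover, the usual reason for assuming self-similarity, namely the scale invariance of the problem, presupposes uniqueness.

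\begin{question}\label{q}
Is a regular entropy solution of \eqref{e:mhd} uniquely determined by its Riemann datum, at least for generic data?
\end{question}

We show in Theorem~\ref{t:mhd} that the answer is negative for every $\gamma>1$. Let us compare this with the earlier examples. First, the solutions contain no intermediate shocks and no vacuum, they have bounded variation, and they take values where the system is strictly hyperbolic. Second, the data fill an open set, so the phenomenon cannot be removed by a small perturbation which breaks a symmetry. Third, the flux is the physical one. We are not aware of a previous example with these features.

The data are close to the end states of a gas dynamical shock which travels along the magnetic field into a cold plasma, slightly faster than the Alfv\'en speed. The regular solution splits this jump into a fast shock followed by a slow shock. The gas between them is heated only by the fast shock, so its entropy is very sensitive to the strength of that shock. A small fast wave which overtakes the fast shock therefore leaves behind large density perturbations. These reach the slow shock and make it emit a larger fast wave. The mechanism is reminiscent of the entropic-acoustic cycle of Foglizzo and Tagger \cite{FT}.

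\subsection{Content of the paper}

Section~\ref{s:crit} contains the general criterion. In Section~\ref{s:pair} we construct a fast and a slow shock between which waves are amplified. In Section~\ref{s:mhd} we add five weak discontinuities to this pair and answer Question~\ref{q}. The classical results we use are stated in the Appendix.

\subsection{Main notation and conventions}

The flux $F$ is smooth and $A=DF$. Where \eqref{e:sys} is strictly hyperbolic, $\lambda_1<\dots<\lambda_n$ are the eigenvalues of $A$, and $r_k$, $l_k$ are dual bases of right and left eigenvectors. We set $\lambda_0=-\infty$ and $\lambda_{n+1}=+\infty$. A \emph{discontinuity} is a triple $(U^-,U^+,s)$ with $U^-\neq U^+$ satisfying the Rankine--Hugoniot conditions
\begin{equation}\label{e:rh}
F(U^+)-F(U^-)=s(U^+-U^-).
\end{equation}
For a square matrix $\M$, we write $|\M|$ for the matrix of the moduli of its entries and $\spr\M$ for its spectral radius. If $\re\mu>0$, then $0^\mu=0$.

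\section{Nonuniqueness results for Riemann problems}\label{s:crit}

\subsection{A preliminary lemma on exponential sums}

The following classical fact will be used to locate unstable eigenvalues. We include its short proof.

\begin{lemma}\label{l:exp}
Let $h(\mu)=\sum_{k=0}^Nc_ke^{-D_k\mu}$, with $0=D_0<D_1<\dots<D_N$ and $c_0\neq0$. If $|c_N|e^{-D_Nm}>|c_0|$ for some $m\in\R$, then $h$ has a zero with $\re\mu>m$.
\end{lemma}

\begin{proof}
Assume not. After a translation by a real number slightly larger than $m$, we have $|c_N|>|c_0|$, and $h$ has no zeros in $\{\re\mu>-\epsilon\}$ for some $\epsilon>0$.

We claim that $\inf_{\re\mu\geq0}|h|>0$. Otherwise $h(x_j+iy_j)\to0$ for some $x_j\geq0$ and $y_j\in\R$. The $x_j$ are bounded, because $h\to c_0$ as $\re\mu\to+\infty$. Along a subsequence, $x_j\to x$ and $h(\cdot+iy_j)$ converges locally uniformly to an exponential sum with constant term $c_0$ which vanishes at $x$. This contradicts Hurwitz's theorem.

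It follows that $g(\mu)=h(\mu)^{-1}\sum_k\overline{c_k}\,e^{-(D_N-D_k)\mu}$ is holomorphic and bounded on $\{\re\mu\geq0\}$. Since $|g|=1$ on the imaginary axis, the Phragm\'en--Lindel\"of principle gives $|g|\leq1$. Letting $\mu\to+\infty$ we get $|c_N|\leq|c_0|$, a contradiction.
\end{proof}

\subsection{Patterns and their scattering matrices}

\begin{definition}\label{d:evol}
Let \eqref{e:sys} be strictly hyperbolic at $U^\pm$. A discontinuity $(U^-,U^+,s)$ is \emph{evolutionary of the $i$-th family} if:
\begin{enumerate}
\item[(E1)] $\lambda_{i-1}(U^-)<s<\lambda_{i+1}(U^+)$;
\item[(E2)] either $\lambda_i(U^+)<s<\lambda_i(U^-)$ (a \emph{shock}), or the $i$-th field is linearly degenerate and $\lambda_i(U^+)=s=\lambda_i(U^-)$ holds for this discontinuity and all nearby ones (a \emph{contact});
\item[(E3)] the vectors $r_1(U^-),\dots,r_{i-1}(U^-)$, $U^+-U^-$, $r_{i+1}(U^+),\dots,r_n(U^+)$ form a basis of $\R^n$.
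\end{enumerate}
A bounded weak solution on $[0,T]\times\R$ is \emph{regular} if there are finitely many $C^1$ curves $x=\xi_i(t)$, disjoint for $t>0$, such that the solution is Lipschitz in each of the regions they delimit and has an evolutionary discontinuity at each of their points. We call these curves \emph{fronts}.
\end{definition}

Conditions (E1)--(E3) are open in the set of discontinuities.

\begin{definition}\label{d:pattern}
A \emph{pattern} consists of states $\bar U_0,\dots,\bar U_n$ and speeds $s_1<\dots<s_n$ such that $(\bar U_{i-1},\bar U_i,s_i)$ is evolutionary of the $i$-th family for every $i$. We write $A_i=A(\bar U_i)$ and $J_i=\bar U_i-\bar U_{i-1}$.
\end{definition}

A pattern is thus a piecewise constant, self-similar regular solution of \eqref{e:sys}--\eqref{e:rp} with $U_-=\bar U_0$ and $U_+=\bar U_n$. We call \emph{sector $i$} the region between the fronts $i$ and $i+1$.

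A \emph{channel} is a pair $\alpha=(i,k)$ with $1\leq i\leq n-1$ and $1\leq k\leq n$. It stands for the waves of the $k$-th family in sector $i$, and we write $\lambda_\alpha,r_\alpha,l_\alpha$ for $\lambda_k,r_k,l_k$ at $\bar U_i$. The channel has an origin $o(\alpha)$ and an end $e(\alpha)$:
$$
(o(\alpha),e(\alpha))=(i,i+1)\ \text{ if }k>i,\qquad
(o(\alpha),e(\alpha))=(i+1,i)\ \text{ if }k\leq i.
$$
By (E1) and (E2),
\begin{equation}\label{e:theta}
\theta_\alpha:=\frac{\lambda_\alpha-s_{e(\alpha)}}{\lambda_\alpha-s_{o(\alpha)}}\in[0,1[\,.
\end{equation}
A wave which reaches the front $e(\alpha)$ at time $t$ left the front $o(\alpha)$ at time $\theta_\alpha t$. We have $\theta_\alpha=0$ exactly when $e(\alpha)=k$ and this front is a contact.

By (E3), the vectors $r_\alpha$ with $o(\alpha)=i$ form a basis together with $J_i$. Hence there are unique real numbers $S_{\alpha\beta}$, vanishing unless $o(\alpha)=e(\beta)$, such that
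\begin{equation}\label{e:S}
r_\beta-\sum_\alpha S_{\alpha\beta}\,r_\alpha\in\R J_{e(\beta)}\qquad\text{for every channel }\beta.
\end{equation}
The \emph{scattering matrix} of the pattern is
$$
\M(\mu)=\big(S_{\alpha\beta}\,\theta_\beta^{\mu+1}\big)_{\alpha,\beta},\qquad\re\mu>-1.
$$
Matrices of this kind are the basis of the stability conditions in \cite{LY,Sch,Lew1}.

\subsection{Nonuniqueness of regular solutions}

\begin{theorem}\label{t:crit}
Let a pattern be given. Assume that there is $\mu\in\C$ such that
\begin{equation}\label{e:crit}
\det(I-\M(\mu))=0,\qquad q:=\re\mu>2,\qquad\spr|\M(2q)|<1.
\end{equation}
Then for every $T>0$ and $\epsilon>0$ the Riemann problem with data $\bar U_0$, $\bar U_n$ has a family $\{U^c\}_{c\in[0,1]}$ of pairwise distinct regular solutions on $[0,T]\times\R$. Each of them has exactly $n$ fronts $\xi_1<\dots<\xi_n$, of the same families and types as those of the pattern, and
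\begin{equation}\label{e:close}
|\dot\xi_i(t)-s_i|\leq\epsilon\,(t/T)^q,\qquad
|U^c(t,x)-\bar U_i|\leq\epsilon\,(t/T)^q\ \text{ in sector }i.
\end{equation}
Moreover $U^c=\bar U_0$ for $x<\xi_1(t)$ and $U^c=\bar U_n$ for $x>\xi_n(t)$.
\end{theorem}

\begin{proof}
We construct the solutions on a small interval $[0,T_0]$, with $O(t^q)$ on the right hand sides of \eqref{e:close}. The statement then follows by decreasing $T_0$ and dilating $(t,x)$ by the factor $T/T_0$. All the constants below are independent of $T_0$, of $c$, and of the parameter $\delta$ introduced in Step~2.

By continuity we can fix $q'\in\,]q,2q[$ and $\vartheta$ with $\spr|\M(q')|<\vartheta<1$. The vector $\omega=\sum_{j\geq0}\vartheta^{-j}|\M(q')|^j(1,\dots,1)^T$ has positive entries and satisfies
\begin{equation}\label{e:omega}
\sum_\beta|S_{\alpha\beta}|\,\theta_\beta^{q'+1}\omega_\beta\leq\vartheta\,\omega_\alpha.
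\end{equation}

{\sc Step 1. A growing solution of the linearized problem.}
Let $z\neq0$ satisfy $z=\M(\mu)z$, with $z$ real if $\mu$ is real. The function
$$
\tau_\alpha(t,x)=\frac{x-\lambda_\alpha t}{s_{o(\alpha)}-\lambda_\alpha}
$$
equals $t$ on the line $x=s_{o(\alpha)}t$, and $\theta_\alpha t$ on the line $x=s_{e(\alpha)}t$. Set $Z^0=Z^n=0$ and, for $1\leq i\leq n-1$,
$$
Z^i(t,x)=c\,\re\sum_{\alpha=(i,k)}\frac{z_\alpha}{|\lambda_\alpha-s_{o(\alpha)}|}\,\big(\max\{\tau_\alpha,0\}\big)^\mu\,r_\alpha.
$$
Since $q>2$, the function $Z^i$ is of class $C^2$ on the plane. It solves $\p_tZ^i+A_i\p_xZ^i=0$, and $\p_x^jZ^i=O(t^{q-j})$ for $j=0,1,2$ when $x=O(t)$. On the line $x=s_it$ we have
\begin{align*}
&(A_i-s_i)Z^i-(A_{i-1}-s_i)Z^{i-1}\\
&\qquad=c\,\re\Big[t^\mu\Big(\sum_{o(\alpha)=i}z_\alpha r_\alpha-\sum_{e(\beta)=i}\theta_\beta^{\mu+1}z_\beta r_\beta\Big)\Big].
\end{align*}
By \eqref{e:S} and $z=\M(\mu)z$, this gives
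\begin{equation}\label{e:lin0}
(A_i-s_i)Z^i-(A_{i-1}-s_i)Z^{i-1}=\zeta_i(t)J_i,\qquad\zeta_i(t)=O(t^q).
\end{equation}
Differentiating along the line, we also get
\begin{equation}\label{e:lin1}
(A_i-s_i)^2\p_xZ^i-(A_{i-1}-s_i)^2\p_xZ^{i-1}\in\R J_i\qquad\text{on }x=s_it.
\end{equation}

{\sc Step 2. Compatible data at time $\delta$.}
Let $0<\delta<T_0$ and $x_i=s_i\delta$. By \eqref{e:lin0}, the states $\bar U_{i-1}+Z^{i-1}(\delta,x_i)$ and $\bar U_i+Z^i(\delta,x_i)$ satisfy \eqref{e:rh}, with speed $s_i+\zeta_i(\delta)$, up to an error $O(\delta^{2q})$.

We modify the speed and add multiples of the $n-1$ vectors $r_\alpha$ with $o(\alpha)=i$, each one on the side where its channel lies. At the pattern, the differential of \eqref{e:rh} with respect to these $n$ parameters has columns $-J_i$ and $|\lambda_\alpha-s_i|\,r_\alpha$, so it is invertible. By the implicit function theorem, corrections of size $O(\delta^{2q})$ make \eqref{e:rh} exact.

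With these states and this speed, \eqref{e:lin1} shows that $\p_xZ^{i-1}(\delta,x_i)$ and $\p_xZ^i(\delta,x_i)$ satisfy the compatibility condition \eqref{e:compat} up to $O(\delta^{2q-1})$. We make it exact by adding multiples of size $O(\delta^{2q-1})$ of the same vectors $r_\alpha$. No correction is made to the left of $x_1$ or to the right of $x_n$.

On each interval $[x_i,x_{i+1}]$ we interpolate the corrections of the values and of the derivatives by a cubic polynomial. We obtain a datum satisfying the hypotheses of Theorem~\ref{t:local}, with
\begin{equation}\label{e:datum}
U(\delta,\cdot)=\bar U_i+Z^i(\delta,\cdot)+O(\delta^{2q}),\qquad
\p_xU(\delta,\cdot)=\p_xZ^i(\delta,\cdot)+O(\delta^{2q-1})
\end{equation}
on $[x_i,x_{i+1}]$. Let $U$ be the corresponding maximal solution, with fronts $\xi_i$.

{\sc Step 3. An estimate independent of $\delta$.}
For $\alpha=(i,k)$ we define, in the closed sector $\xi_i(t)\leq x\leq\xi_{i+1}(t)$,
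$$
y_\alpha=(\lambda_\alpha-s_{o(\alpha)})\,|\lambda_\alpha-s_{o(\alpha)}|\,\big(l_k(U)\p_xU-l_\alpha\p_xZ^i\big).
$$
We claim that, if $T_0$ is small, then $U$ exists up to time $T_0$ and
\begin{equation}\label{e:boot}
|y_\alpha(t,x)|\leq\omega_\alpha t^{q'-1}\qquad\text{for every channel }\alpha.
\end{equation}
By \eqref{e:datum} we have $y_\alpha(\delta,\cdot)=O(\delta^{2q-1})$, so \eqref{e:boot} holds strictly at time $\delta$.

Assume \eqref{e:boot} on $[\delta,t_1]$, with $t_1\leq T_0$. As $q'>q$, both $\p_xU$ and $\p_tU$ are $O(t^{q-1})$. We integrate along the fronts and then across the sectors, whose width is $O(t)$. Using also \eqref{e:rh} and $J_i\neq0$, we find
\begin{equation}\label{e:rough}
U-\bar U_i=O(t^q)\ \text{ in sector }i,\qquad\dot\xi_i-s_i=O(t^q),\qquad\xi_i-s_it=O(t^{q+1}).
\end{equation}

Consider a $k$-characteristic of $U$ in sector $i$, and let $\alpha=(i,k)$. Along it, the derivative of $l_k(U)\p_xU$ is $O(t^{2q-2})$ by \eqref{e:john}. The derivative of $l_\alpha\p_xZ^i$ is $(\lambda_k(U)-\lambda_\alpha)\,l_\alpha\p_x^2Z^i=O(t^{2q-2})$, and that of $\tau_\alpha$ is $O(t^q)$. Hence, for two of its points $(t',x')$ and $(t,x)$ with $t'\leq t$,
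\begin{equation}\label{e:char}
y_\alpha(t,x)=y_\alpha(t',x')+O(t^{2q-1}),\qquad
\tau_\alpha(t,x)=\tau_\alpha(t',x')+O(t^{q+1}).
\end{equation}
Traced backward, the characteristic stays in the closed sector until it meets the front $o(\alpha)$ or the line $t=\delta$. Indeed, either the $k$-characteristics enter the front $e(\alpha)$ transversally, or this front is itself a $k$-characteristic.

Apply this to a channel $\beta$, starting at time $t$ from the front $e(\beta)$. If the characteristic meets the front $o(\beta)$ at time $t'$, then $t'=\theta_\beta t+O(t^{q+1})$ by \eqref{e:rough} and \eqref{e:char}. If it meets the line $t=\delta$, we use \eqref{e:datum}. In both cases
\begin{equation}\label{e:in}
|y_\beta|\leq\omega_\beta(\theta_\beta t)^{q'-1}+Ct^{2q-1}\qquad\text{on the front }e(\beta).
\end{equation}

Next, differentiating \eqref{e:rh} along the front $i$ gives
$$
(A(U^+)-\dot\xi_i)^2\p_xU^+-(A(U^-)-\dot\xi_i)^2\p_xU^-=-\ddot\xi_i\,(U^+-U^-).
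$$
In particular $\ddot\xi_i=O(t^{q-1})$. By \eqref{e:rough}, replacing $A(U^\pm)$, $\dot\xi_i$ and $U^+-U^-$ by their values for the pattern produces an error $O(t^{2q-1})$. The same is true if we evaluate \eqref{e:lin1} at $x=\xi_i(t)$. Subtracting the two relations, we obtain
$$
\sum_{o(\alpha)=i}y_\alpha r_\alpha-\sum_{e(\beta)=i}\theta_\beta^2\,y_\beta r_\beta\in\R J_i+O(t^{2q-1}).
$$
By \eqref{e:S}, this means that $y_\alpha=\sum_\beta S_{\alpha\beta}\theta_\beta^2y_\beta+O(t^{2q-1})$ on the front $o(\alpha)$. Together with \eqref{e:in} and \eqref{e:omega}, it yields
$$
|y_\alpha|\leq\vartheta\,\omega_\alpha t^{q'-1}+Ct^{2q-1}
$$
on that front, and then in the whole sector by \eqref{e:char} and \eqref{e:datum}. Since $q'<2q$, for small $T_0$ the right hand side is at most $\frac{1+\vartheta}2\omega_\alpha t^{q'-1}$.

By continuity, \eqref{e:boot} and \eqref{e:rough} hold as long as $U$ exists and $t\leq T_0$. They exclude each of the three alternatives in Theorem~\ref{t:local}, and the claim is proved.

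{\sc Step 4. Conclusion.}
Let $\delta\to0$. The fronts are bounded in $C^{1,1}$, and the solutions are uniformly Lipschitz in each sector. Along a subsequence, the fronts converge in $C^1$ and the solutions converge uniformly on compact subsets of the open limit sectors. The limit $U^c$ is a weak solution on $]0,T_0]\times\R$ which satisfies \eqref{e:rough}. It is regular, because (E1)--(E3) are open conditions. It is bounded and coincides with the Riemann datum for $|x|\geq Ct$, so it attains this datum in $L^1_{\rm loc}$.

By \eqref{e:boot} and \eqref{e:rough}, we have $\p_xU^c=\p_xZ^i+O(t^{q'-1})$ almost everywhere in sector $i$. Choose $\alpha=(i,k)$ with $z_\alpha\neq0$, and $s\in\,]s_i,s_{i+1}[$. Then $l_\alpha\p_xZ^i(t,st)=c\,\re(C_\alpha t^{\mu-1})$, where $C_\alpha\neq0$ is real if $\mu$ is real. If $U^c=U^{c'}$, it follows that $(c-c')\re(C_\alpha t^{\mu-1})=O(t^{q'-1})$ as $t\to0$. Since $q'>q$, this forces $c=c'$.
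\end{proof}

\section{An unstable pair of magnetohydrodynamic shocks}\label{s:pair}

\subsection{The system in Lagrangian coordinates}\label{ss:lag}

Replacing $(\rho,p,\bb)$ by $(\rho/B^2,p/B^2,\bb/B)$, we may assume $B=1$. Let $x$ be the mass coordinate, $V=1/\rho$ and $\bw=V\bb$. By Remark~\ref{r:wagner}, system \eqref{e:mhd} is equivalent to \eqref{e:sys} with
\begin{equation}\label{e:lag}
U=(V,u,\bv,\bw,E),\qquad F(U)=(-u,\,P,\,-\bb,\,-\bv,\,Pu-\bb\cdot\bv).
\end{equation}
This flux is smooth on $\{V>0\}$, whatever the sign of $p$.

We recall its characteristic structure (see \cite{JT}). Put $a^2=\gamma p/V$. For $p>0$ and $\bb\neq0$ the eigenvalues are distinct. They are $\lambda_4=0$, the Alfv\'en speeds $\lambda_6=-\lambda_2=V^{-1/2}$, and the slow and fast speeds $\lambda_5=-\lambda_3$ and $\lambda_7=-\lambda_1$, which solve
\begin{equation}\label{e:disp}
(\lambda^2-a^2)(V\lambda^2-1)=\lambda^2|\bb|^2.
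\end{equation}
The odd fields are genuinely nonlinear and the even ones are linearly degenerate. The function $-\log(pV^\gamma)$ is a strictly convex entropy with zero flux.

We call a state \emph{planar} if $\bv=(v,0)$ and $\bb=(b,0)$. Planar solutions solve a $5\times5$ system for $(V,u,v,w,E)$, where $w=Vb$. At a planar state the matrix $A$ is block diagonal. The planar block carries the families $1,3,4,5,7$. The other block acts on the second components of $\bv$ and $\bw$, and has eigenvectors $(1,\mp\sqrt V)$ with eigenvalues $\pm V^{-1/2}$. Smooth planar solutions satisfy
\begin{equation}\label{e:prim}
\begin{gathered}
\p_tV=\p_xu,\qquad\p_tu+\p_xp+b\,\p_xb=0,\qquad\p_tv=\p_xb,\\
V\p_tb+b\,\p_xu=\p_xv,\qquad\p_tp+a^2\p_xu=0.
\end{gathered}
\end{equation}
Finally, the components $v$ and $w$ of \eqref{e:rh} show that across a planar discontinuity
\begin{equation}\label{e:bjump}
(s^2V^+-1)\,b^+=(s^2V^--1)\,b^-.
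\end{equation}

\subsection{A switch-on shock followed by a switch-off shock}\label{ss:deg}

We start from a degenerate configuration in which everything can be computed. In this subsection we work with the planar system. Let
$$
\kappa=\frac{\gamma-1}{\gamma+1}\in\,]0,1[\,,\qquad b=\sqrt{2\eps-(\gamma-1)\eps^2},
$$
where $\eps>0$ is small. We define three planar states by the following table.
$$
\begin{array}{c|ccccc}
&V&u&v&b&p\\ \hline
U_L&\kappa(1+\eps)&0&0&0&(1-\kappa)(1+\eps)\\
U_M&1&\kappa(1+\eps)-1&-b&b&\frac{\gamma-1}2\,\eps^2\\
U_R&1+\eps&-(1-\kappa)(1+\eps)&0&0&0
\end{array}
$$
Note that $P_M=\eps$. At all three states,
$$
U-F(U)=\big(V_L,\,-p_L,\,0,\,0,\,p_L^2/2\big).
$$
So $(U_L,U_M,1)$ and $(U_M,U_R,1)$ are discontinuities, known as a switch-off and a switch-on shock respectively. The jumps are
\begin{equation}\label{e:JK}
\begin{aligned}
J:=U_M-U_L&=(1-V_L,\ V_L-1,\ -b,\ b,\ \eps u_M+b^2),\\
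K:=U_M-U_R&=(-\eps,\ \eps,\ -b,\ b,\ \eps u_M+b^2).
\end{aligned}
\end{equation}

At $U_L$ the planar eigenvalues are $0$, $\pm V_L^{-1/2}$ and $\pm a_L$. They are simple, since
$$
a_L=\sqrt{(1+\kappa)/\kappa}>V_L^{-1/2}>1.
$$
The eigenvectors of the families $1$, $3$, $4$ are
\begin{equation}\label{e:outL}
(1,a_L,0,0,-p_L),\qquad(0,0,1,\sqrt{V_L},0),\qquad\Big(1,0,0,0,\frac{p_L}{\gamma-1}\Big).
\end{equation}
They are annihilated by the two covectors
$$
\ell'=dw-\sqrt{V_L}\,dv,\qquad\ell''=\frac{(\gamma-1)\,dE-p_L\,dV}{V_L}+a_L\,du,
$$
for which
\begin{equation}\label{e:lJ}
\ell'J=(1+\sqrt{V_L})\,b,\qquad\ell''J=-(1-\kappa)\Big(\frac{1-\kappa}\kappa+a_L\Big)+O(\eps).
\end{equation}
Hence $J$ and the vectors \eqref{e:outL} are independent, and their annihilator is spanned by
$$
\ell=\frac{\ell'}{\ell'J}-\frac{\ell''}{\ell''J}.
$$

From now on, $\lambda_k$ and $r_k$ without argument are evaluated at $U_M$. We expand $K=\sum_kj_kr_k$ and define, for $k\in\{1,3,4,5\}$,
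\begin{equation}\label{e:g}
g_k=-\frac{j_k}{j_7}\cdot\frac{\ell r_k}{\ell r_7},\qquad D_k=\frac1{\lambda_7-1}+\frac1{1-\lambda_k}.
\end{equation}
The number $g_k$ does not depend on the normalization of $\ell$ or of the eigenvectors. It will be the gain of a fast wave which is reflected into the $k$-th family by the right shock, and back into the fast family by the left shock.

\begin{lemma}\label{l:gain}
As $\eps\to0$, we have $j_7\,\ell r_7\to1$ and $\ell K\to1$. Moreover, for $k\in\{1,3,4,5\}$,
$$
\eps D_k=1+O(\eps),\qquad\eps g_k=O(1),\qquad\eps g_5\to\frac{2\Lambda}\gamma,
$$
where
$$
\Lambda=\frac1{1-\kappa+\sqrt{\kappa(1+\kappa)}}-\frac1{1+\sqrt\kappa}>0.
$$
\end{lemma}

\begin{proof}
The inequality $\Lambda>0$ is equivalent to $\sqrt{1+\kappa}<1+\sqrt\kappa$.

{\sc Step 1. Eigenvectors at $U_M$.}
Here $V=1$ and $a^2=\gamma(\gamma-1)\eps^2/2$. Let $\lambda$ be a root of \eqref{e:disp} and set $\chi=b/(1-\lambda^2)$, so that $\lambda^2(1+b\chi)=a^2$. By \eqref{e:prim}, a right eigenvector $r$ and a left eigenvector $\tilde l$ are given by
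\begin{gather*}
(dV,du,dv,db,dp)(r)=(1,\,-\lambda,\,-\lambda\chi,\,\lambda^2\chi,\,-a^2),\\
\tilde l=-\lambda\,du-\lambda\chi\,dv+\lambda^2\chi\,db-dp.
\end{gather*}
For $r_4$ we take $(dV,du,dv,db,dp)(r_4)=(1,0,0,0,0)$. At $U_M$ the remaining differentials are
\begin{equation}\label{e:diff}
dw=db+b\,dV,\qquad
dE=\frac{dp+p_M\,dV}{\gamma-1}+u_M\,du-b\,dv+b\,dw-\frac{b^2}2\,dV.
\end{equation}
In particular $dw(r)=\chi$ and $dw(r_4)=b$. From \eqref{e:disp} we get
\begin{equation}\label{e:asym}
\begin{aligned}
&\lambda^2=a^2(1+O(\eps)),&&\chi=b\,(1+O(\eps^2))&&\text{for }k=3,5,\\
&\lambda^2=1+2\eps+O(\eps^2),&&b\chi=-1+O(\eps^2)&&\text{for }k=1,7.
\end{aligned}
\end{equation}
This proves the assertion on $D_k$.

{\sc Step 2. The coefficients $j_k$.}
By \eqref{e:JK} and \eqref{e:diff},
$$
db(K)=b(1+\eps),\qquad
dp(K)=-(\gamma-1)\,b^2\Big(1+\frac\eps2\Big)+p_M\eps=-2(\gamma-1)\eps+O(\eps^2).
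$$
Therefore, for $k\neq4$,
$$
j_k=\frac{\tilde lK}{\tilde lr}
=\frac{-\lambda\eps+\lambda b\chi\big(1+\lambda(1+\eps)\big)+2(\gamma-1)\eps+O(\eps^2)}{\lambda^2+a^2+(\lambda^2+\lambda^4)\chi^2}.
$$
For $k=3,5$ the numerator is $2(\gamma-1)\eps+O(\eps^2)$ and the denominator is $\gamma(\gamma-1)\eps^2(1+O(\eps))$. For $k=1,7$ the numerator is $-\lambda(1+\lambda)+O(\eps)$ and the denominator is $\eps^{-1}(1+O(\eps))$. Since also $\sum_kj_k=dV(K)=-\eps$, we conclude that
\begin{equation}\label{e:j}
j_3,\,j_5=\frac2{\gamma\eps}+O(1),\qquad j_4=O(\eps^{-1}),\qquad
j_1=O(\eps^2),\qquad j_7=-2\eps+O(\eps^2).
\end{equation}

{\sc Step 3. The coefficients $\ell r_k$.}
For $k=3,4,5$ the components of $r_k$ are $dV=1$, $du=O(\eps)$, $dv=O(\eps b)$, $dw=b(1+O(\eps))$ and $dE=O(\eps)$. Thus
$$
\ell'r_k=b\,(1+O(\eps)),\qquad\ell''r_k=-\frac{1-\kappa}\kappa+O(\eps),
$$
and \eqref{e:lJ} gives
$$
\ell r_k=\frac1{1+\sqrt\kappa}-\frac1{1-\kappa+\kappa a_L}+O(\eps)=-\Lambda+O(\eps).
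$$
For $k=1,7$ we have $\ell'r_k=\chi(1+\lambda\sqrt{V_L})$ and $\ell''r_k=O(1)$, so that
$$
\ell r_1=O(\eps^{-1}),\qquad\ell r_7=-\frac1{2\eps}+O(1).
$$
Combined with \eqref{e:j}, these formulas prove the assertions on $j_7\,\ell r_7$ and on $g_k$. Finally, $\ell'K=\ell'J$ and $\ell''K=O(\eps)$, so $\ell K=1+O(\eps)$.
\end{proof}

\subsection{Perturbation to evolutionary shocks}

The two shocks above have the same speed and are not evolutionary for the $7\times7$ system. Moreover $p_R=0$. One small perturbation removes all these degeneracies.

For planar states close to $U_L$, $U_M$, $U_R$ we keep the notation $J$, $K$, $j_k$, $g_k$. The covector $\ell$ is continued as an annihilator of $J$, $r_1(U_L)$, $r_3(U_L)$ and $r_4(U_L)$, and it is extended by zero on the two non-planar components.

\begin{propos}\label{p:pair}
Let $\gamma>1$ and $N\geq2$. There exist planar states $U_L$, $U_M$, $U_R$ with positive $V$, $p$ and $b$, speeds $0<s_5<\lambda_6<s_7$, and a number $m>N$, with the following properties.
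\begin{enumerate}
\item[(i)] $(U_L,U_M,s_5)$ and $(U_M,U_R,s_7)$ are evolutionary shocks for \eqref{e:lag}, of the families $5$ and $7$ respectively. Moreover $p_LV_L^\gamma>p_MV_M^\gamma>p_RV_R^\gamma$.
\item[(ii)] $\ell\,(A(U_M)-s_5)(A(U_M)-s_7)^{-1}K\neq0$.
\item[(iii)] The numbers
$$
\Theta_k=\frac{\lambda_7-s_7}{\lambda_7-s_5}\cdot\frac{s_5-\lambda_k}{s_7-\lambda_k}
$$
satisfy $0<\Theta_5<\Theta_4<\Theta_3<\Theta_1<1$ and
$$
|g_5|\,\Theta_5^{m+1}>1,\qquad\sum_{k\in\{1,3,4,5\}}|g_k|\,\Theta_k^{2m+1}<1.
$$
\end{enumerate}
\end{propos}

\begin{proof}
{\sc Step 1. Choice of $\eps$.}
Let $\nu=\frac34\eps\log(1/\eps)$. By Lemma~\ref{l:gain}, $e^{-\nu D_k}=\eps^{3/4}(1+o(1))$. We can therefore fix $\eps$ so small that $j_7\,\ell r_7\neq0$, $\ell K\neq0$, $p_LV_L^\gamma>p_M$, and
\begin{equation}\label{e:nu}
|g_5|\,e^{-\nu D_5}>1,\qquad\sum_k|g_k|\,e^{-2\nu D_k}<1.
\end{equation}

{\sc Step 2. The perturbed states.}
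For small $\eta>0$, we change $U_R$ by setting $p_R=b_R=\eta$, and we keep $s_7=1$. In the degenerate configuration, $1$ is not a planar eigenvalue at $U_M$ or at $U_L$. So the implicit function theorem gives a nearby planar state $U_M$ such that $(U_M,U_R,1)$ is a discontinuity. By \eqref{e:bjump}, $(V_M-1)b_M=\eps\eta$, and hence $V_M>1$.

Set $s_5=1/V_M$. Then $s_5<\lambda_6=V_M^{-1/2}<s_7$, and $s_5\to1$ as $\eta\to0$. The implicit function theorem gives a nearby planar state $U_L$ such that $(U_L,U_M,s_5)$ is a discontinuity. By \eqref{e:bjump},
$$
(1-s_5^2V_L)\,b_L=(1-V_M^{-1})\,b_M>0,
$$
and so $b_L>0$. The $7\times7$ system is thus strictly hyperbolic at the three states.

{\sc Step 3. Verification for small $\eta$.}
As $\eta\to0$, the speed $\lambda_5(U_L)$ tends to $(\kappa(1+\eps))^{-1/2}>1$, and $\lambda_7(U_R)$ tends to $(1+\eps)^{-1/2}<1$. At $U_M$, the inequalities $\lambda_5<1<\lambda_7$ remain strict in the limit. Together with $0<s_5<\lambda_6<s_7$, this gives (E1) and (E2) for both shocks.

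For the fast shock, (E3) is the condition $j_7\neq0$. For the slow shock, (E3) splits into two parts. The planar part follows from $\ell r_7\neq0$. The other part holds because $(1,\sqrt{V_L})$ and $(1,-\sqrt{V_M})$ are independent. The inequalities for $pV^\gamma$ are strict at $\eta=0$. This proves (i).

The expression in (ii) involves only the planar block, and it tends to the value of $\ell K$ at $\eta=0$, which is not zero.

The ordering of the $\Theta_k$ follows from that of the $\lambda_k$. Since
$$
\Theta_k=\Big(1-\frac{s_7-s_5}{\lambda_7-s_5}\Big)\Big(1-\frac{s_7-s_5}{s_7-\lambda_k}\Big),
$$
the choice $m=\nu/(s_7-s_5)$ gives $m\to+\infty$, $\Theta_k^{m+1}\to e^{-\nu D_k}$ and $\Theta_k^{2m+1}\to e^{-2\nu D_k}$. The $g_k$ are continuous in $\eta$, so (iii) follows from \eqref{e:nu}.
\end{proof}

\section{Application to the Riemann problem of magnetohydrodynamics}\label{s:mhd}

We can now answer Question~\ref{q}. Let $\Omega\subset\R^7$ be the set of states with $\rho>0$, $p>0$ and $\bb\neq0$.

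\begin{theorem}\label{t:mhd}
Let $\gamma>1$, $B\neq0$ and $N\geq2$. There is a nonempty open set $\mathcal O\subset\Omega\times\Omega$ such that, for every $(U_-,U_+)\in\mathcal O$ and every $T>0$, the Riemann problem for \eqref{e:mhd} has a continuum of regular solutions on $[0,T]\times\R$. Each of them has the following properties.
\begin{enumerate}
\item[(i)] It takes values in a compact subset of $\Omega$ and has exactly seven fronts: two fast shocks, two rotational discontinuities, two slow shocks and one contact discontinuity.
\item[(ii)] The entropy of a fluid particle increases strictly when it crosses a shock, and is otherwise constant.
\item[(iii)] The speeds of the fronts and the values between the fronts differ by $O(t^N)$ from those of one fixed self-similar regular solution.
\end{enumerate}
\end{theorem}

\begin{proof}
By Remark~\ref{r:wagner} we may work with the Lagrangian system \eqref{e:lag}. Let $U_L$, $U_M$, $U_R$, $s_5$, $s_7$ and $m$ be given by Proposition~\ref{p:pair}.

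{\sc Step 1. An open set of patterns.}
Take a state $\bar U_7$ near $U_R$, speeds $s_5'$, $s_7'$ near $s_5$, $s_7$, and small numbers $\sigma_1,\sigma_2,\sigma_3,\sigma_4,\sigma_6$. We define $\bar U_6,\dots,\bar U_0$ in this order. For $i=7$ and $i=5$, let $\bar U_{i-1}$ be the state, near $U_M$ and near $U_L$ respectively, such that $(\bar U_{i-1},\bar U_i,s_i')$ is a discontinuity. For the other indices, let $\bar U_{i-1}=H_i(\sigma_i;\bar U_i)$, where $H_i$ is the Hugoniot curve of Theorem~\ref{t:lax}. At the base point $\bar U_7=U_R$, $s_i'=s_i$, $\sigma_i=0$ we have
$$
\bar U_0=\dots=\bar U_4=U_L,\qquad\bar U_5=\bar U_6=U_M.
$$

We claim that the map from these $14$ parameters to $(\bar U_0,\bar U_7)$ is a local diffeomorphism at the base point. Fix $\bar U_7$, differentiate $\bar U_0$ with respect to the other seven parameters, and multiply by the invertible matrix $A(U_L)-s_5$. By \eqref{e:rh}, we obtain nonzero multiples of
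$$
r_1(U_L),\dots,r_4(U_L),\qquad J,\qquad r_6,\qquad(A(U_M)-s_5)(A(U_M)-s_7)^{-1}K.
$$
The first six vectors are independent by (E3), and they are annihilated by $\ell$. The last one is not, by Proposition~\ref{p:pair}(ii). This proves the claim.

Now restrict the parameters to a small neighborhood of the base point, to be decreased below. Require that all the $\sigma_i$ be nonzero, and that $\sigma_1$ and $\sigma_3$ have the sign which gives evolutionary shocks. By Theorem~\ref{t:lax} and Proposition~\ref{p:pair}(i), each such choice defines a pattern, and its four shocks strictly increase the physical entropy. Let $\mathcal O$ be the set of the corresponding pairs $(\bar U_0,\bar U_7)$. It is open and nonempty.

{\sc Step 2. The limit of the scattering matrix.}
Let the parameters tend to the base point. At each weak front $i\in\{1,2,3,4,6\}$, the speed tends to the $i$-th eigenvalue and the line $\R J_i$ tends to the $i$-th eigenspace. The bases in (E3), suitably normalized, therefore remain bases in the limit, and the denominators in \eqref{e:theta} do not vanish. Hence $\M(\mu)$ converges to a matrix $\M^0(\mu)$, locally uniformly in $\{\re\mu>-1\}$.

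Consider the directed graph on the channels which has an arrow $\beta\to\alpha$ when the limit of $S_{\alpha\beta}$ is not zero. By \eqref{e:S}, a weak front $i$ transmits each family $k\neq i$ with coefficient $1$, absorbs the family $i$, and reflects nothing.

In the sectors $1,\dots,4$, a left-moving channel then feeds only left-moving channels further to the left. A right-moving channel there is fed only by right-moving channels further to the left. So no cycle meets these sectors. In the sectors $5$ and $6$, the family $6$ is absorbed at the front $6$. The only possible simple cycles are therefore
\begin{equation}\label{e:cycle}
(5,7)\to(6,7)\to(6,k)\to(5,k)\to(5,7),\qquad1\leq k\leq5.
\end{equation}

We compute their weights. Since $K=\sum_kj_kr_k$, the coefficient of the reflection at the front $7$ is $-j_k/j_7$. It vanishes for $k=2$, because $K$ is planar. Applying $\ell$ to \eqref{e:S}, we see that the coefficient of the reflection at the front $5$ is $\ell r_k/\ell r_7$. The product of the four factors \eqref{e:theta} is $\Theta_k$. So the cycle \eqref{e:cycle} has weight $g_k\Theta_k^{\mu+1}$ for $k\in\{1,3,4,5\}$.

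All these cycles have length four and pass through the channel $(5,7)$. Expanding the determinants over disjoint cycles, we get, for $\zeta\in\C$,
\begin{align*}
\det(I-\M^0(\mu))&=1-\sum_kg_k\Theta_k^{\mu+1},\\
\det\big(I-\zeta|\M^0(2m)|\big)&=1-\zeta^4\sum_k|g_k|\,\Theta_k^{2m+1}.
\end{align*}
By Proposition~\ref{p:pair}(iii) and Lemma~\ref{l:exp}, the first function has a zero with $\re\mu>m$. The second one has no zeros with $|\zeta|\leq1$, that is, $\spr|\M^0(2m)|<1$.

{\sc Step 3. Conclusion.}
We use Hurwitz's theorem and the continuity of the spectral radius. If the neighborhood in Step~1 is small enough, then for each of our patterns $\det(I-\M(\mu))$ has a zero with $q=\re\mu>m$, and $\spr|\M(2m)|<1$. The entries of $|\M(2q)|$ do not exceed those of $|\M(2m)|$, so \eqref{e:crit} holds.

Theorem~\ref{t:crit} now provides a continuum of regular solutions. They satisfy (iii) because $q>N$, and they satisfy (i) if $\epsilon$ is small in \eqref{e:close}. For small $\epsilon$ the strict entropy inequalities at the shocks also persist. In the sectors the solutions are Lipschitz, so $\p_t(pV^\gamma)=0$ there, and by Theorem~\ref{t:lax} no entropy is produced at the other three fronts. This proves (ii).
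\end{proof}

\begin{remark}
Theorem~\ref{t:mhd} does not assert that two \emph{self-similar} regular solutions exist. In fact, Step~1 shows that the self-similar solution is isolated among those with the same structure. Also, $T$ is arbitrary but the family depends on $T$: we do not follow a given solution after it has left a neighborhood of the pattern.
\end{remark}

\appendix

\section{Classical results on discontinuous solutions}

We first state the local existence and continuation theorem for piecewise $C^1$ solutions. It is the theory of free boundary problems of Li and Yu \cite{LY}, applied near each front (see also \cite{LK} for its use with shocks and contacts). Its solvability condition is that \eqref{e:rh} determine the speed and the outgoing characteristic components in terms of the other components, which is the content of (E1)--(E3). The fronts start from distinct points, so no condition on the scattering matrix is involved.

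\begin{theorem}[Li and Yu, \cite{LY}]\label{t:local}
Given a pattern, there is $R_0>0$ with the following property. Let $x_1<\dots<x_n$. Assume that $U(t_0,\cdot)$ equals $\bar U_0$ for $x<x_1$ and $\bar U_n$ for $x>x_n$, and that on each $[x_i,x_{i+1}]$ it is of class $C^1$ with values in the open ball $B_{R_0}(\bar U_i)$. Assume that at each $x_i$ the one-sided limits satisfy \eqref{e:rh} for some $s$, together with
\begin{equation}\label{e:compat}
(A(U^+)-s)^2\p_xU^+-(A(U^-)-s)^2\p_xU^-\in\R\,(U^+-U^-).
\end{equation}
Then, on a maximal interval $[t_0,t^*[$, there is a unique solution with $n$ disjoint $C^2$ fronts issuing from the points $x_i$, which is constant outside the extreme fronts and which in sector $i$ is $C^1$ up to the boundary, with values in $B_{R_0}(\bar U_i)$. If $t^*<+\infty$, then on $[t_0,t^*[$ at least one of the following occurs: $\p_xU$ is unbounded; the distance between two fronts has infimum zero; the values in some sector $i$ approach $\p B_{R_0}(\bar U_i)$.
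\end{theorem}

For a $C^1$ solution with values in a compact set of strict hyperbolicity, the function $l_k(U)\p_xU$ is $C^1$ along the $k$-characteristics. Its derivative is a quadratic form in $\p_xU$ with coefficients depending smoothly on $U$ (see \cite{Joh,LY}). In particular
\begin{equation}\label{e:john}
\big|(\p_t+\lambda_k(U)\p_x)\big(l_k(U)\p_xU\big)\big|\leq C\,|\p_xU|^2.
\end{equation}

The next statement collects the standard properties of weak discontinuities.

\begin{theorem}[Lax, \cite{Lax}; see also {\cite[Chapter VIII]{Daf}}]\label{t:lax}
Let \eqref{e:sys} be strictly hyperbolic at $U_*$. Near $(U_*,U_*,\lambda_i(U_*))$, the discontinuities are exactly the triples $(H_i(\sigma;U),U,s(\sigma;U))$ with $\sigma\neq0$, for smooth functions satisfying
$$
H_i(0;U)=U,\qquad\p_\sigma H_i(0;U)=r_i(U),\qquad s(0;U)=\lambda_i(U).
$$
If the $i$-th field is linearly degenerate, they are evolutionary contacts and produce no entropy. If it is genuinely nonlinear, then for one sign of $\sigma$ they are evolutionary shocks, and they strictly dissipate any given entropy with positive definite Hessian.
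\end{theorem}

\begin{remark}\label{r:wagner}
The change of variables $dX=V\,dx+u\,dt$, with $X(0,0)=0$, gives a one-to-one correspondence between the bounded weak solutions of the Eulerian and of the Lagrangian system whose density is bounded above and away from zero. It preserves the entropy inequality (Wagner \cite{Wag}). It also preserves Riemann data and piecewise Lipschitz regularity.

The characteristic directions in the state space are unchanged, and every speed $\lambda$ becomes $u+V\lambda$, so (E1) and (E2) are preserved. Condition (E3) says that the jump relations are nondegenerate with respect to the speed and the outgoing amplitudes. Consider the last six components of \eqref{e:rh} together with the two equations $u^\pm+sV^\pm=\dot X$. Eliminating $\dot X$ gives the Lagrangian jump relations, and eliminating $s$ gives the Eulerian ones. So (E3) is preserved as well.
\end{remark}

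\end{document}
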